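\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
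\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\mn}[1]{[\![#1]\!]}

\title{Subcritical quasilinear systems of singular SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct local-in-time renormalised solutions of quasilinear parabolic systems of singular SPDEs, of any order and in any dimension. The counterterms are local and respect the divergence structure of the equation. In non-divergence form they can be chosen to obey the chain rule. The result holds throughout the part of the subcritical regime in which variances do not blow up, and it extends to coefficients that depend on derivatives of the solution. The proof expands the nonlinear resolvent of the equation. This object does not depend on the point at which the coefficients are frozen, and so non-local counterterms never arise.
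\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with systems of singular SPDEs of the form
\begin{equation}\label{main}
\partial_t u=\cD\big(F(u)+g(u)\xi\big)
\end{equation}
on $\R_+\times\T^d$, where $u$ takes values in an open set $\cO\subset\R^n$ and $\xi$ is a vector-valued noise. Here $\cD$ is a matrix of spatial differential operators with constant coefficients and order at most $s\ge0$, typically the identity or the divergence. The function $g$ is smooth, and $F$ is a \emph{differential polynomial}:
\[
F(u)=\sum_pF_p(u)\,\partial^pu,\qquad \partial^pu=\partial^{p_1}u\otimes\dots\otimes\partial^{p_m}u .
\]
The sum runs over finitely many tuples $p=(p_1,\dots,p_m)$, $m\ge0$, of non-zero spatial multi-indices, and the $F_p$ are smooth on $\cO$. We call $|p|=\sum_i|p_i|$ the \emph{weight} of a term. We suppose that $F$ has weight at most $\bar q\ge1$, so that \eqref{main} has order $q=s+\bar q$. The best understood example is the quasi-generalised KPZ equation
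\begin{equation}\label{qkpz}
\partial_tu=a(u)\partial_x^2u+f(u)(\partial_xu)^2+k(u)\partial_xu+h(u)+g(u)\xi .
\end{equation}

If the principal part does not depend on $u$, regularity structures provide a general solution theory \cite{Hai14,BHZ,CH,BCCH}, whose behaviour under changes of variables is studied in \cite{BGHZ}. Renormalisation group methods give another route \cite{Kup,Duch,CF}. The quasilinear theory began with \cite{OW,FG,BDH} and has developed along three lines.
\begin{itemize}
\item Paracontrolled calculus reaches the regularity of space-time white noise for \eqref{qkpz}, once the enhanced noise is given \cite{BM}.
\item With decorated trees, Gerencs\'er and Hairer \cite{GH} solve quasilinear equations in the whole subcritical regime, but their counterterms may be non-local functions of $u$. After the special case in \cite{Ger}, locality was proved for \eqref{qkpz} with white noise by Bruned, Gerencs\'er and Nadeem \cite{BGN}, and for rougher noise by Bruned and Dotsenko \cite{BD}. The approach of \cite{BHK} also applies to coupled equations of KPZ type. It assumes the convergence of models that are not translation invariant (on which see \cite{BSS}), and needs a further assumption to make the counterterm local.
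\item With multi-indices, one has a priori bounds \cite{OSSW} and stochastic estimates \cite{LOTT} for a scalar second-order equation, and stochastic estimates for scalar equations of thin-film type \cite{GT}.
\end{itemize}

It is pointed out in \cite{BGN} that a theory as general as the semilinear one is missing, and that the obstruction is the locality of the counterterms. The proofs of locality in \cite{BGN,BD} rest on the algebra of the particular equation \eqref{qkpz}. We give a solution theory with local counterterms for the whole class \eqref{main}.

Let $\cD_0$ be the part of $\cD$ of order exactly $s$. For $c\in\cO$ set
\[
B_c=\sum_{|p_1|=\bar q}F_{(p_1)}(c)\,\partial^{p_1},\qquad L_c=\partial_t-\cD_0B_c .
\]

\begin{assumption}\label{A1}
For every $c\in\cO$ and every non-zero frequency, the eigenvalues of the symbol of $\cD_0B_c$ have negative real part. (In particular, $q$ is even.)
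\end{assumption}

For $z=(t,x)$ we write $|z|=|t|^{1/q}+|x|$, $\langle z\rangle=1+|z|$ and $\mu z=(\mu^qt,\mu x)$. H\"older spaces refer to this distance, and $\varphi_z^\mu=\mu^{-q-d}\varphi(\mu^{-1}(\cdot-z))$.

Let $\zeta$ be a vector-valued Gaussian white noise or a homogeneous marked Poisson process. It lives either on $\R\times\T^d$, in which case we set $d_*=q+d$, or on $\T^d$, in which case $d_*=d$. For a function $X$ of $\zeta$, we denote by $X^{[r]}$ its value after $\zeta$ has been resampled independently outside the ball of radius $r$ about the origin.

\begin{assumption}\label{A2}
The noise $\xi$ is a function of $\zeta$ that commutes with translations. There are $\rho,\beta>0$ with
\begin{equation}\label{exponents}
\alpha:=\bar q-\rho>0,\qquad \rho-\alpha<\beta\wedge\tfrac{d_*}2,
\end{equation}
such that, for every $P<\infty$,
\begin{equation}\label{noise}
\|\xi(\varphi_0^\mu)\|_{L^P}+r^\beta\|(\xi-\xi^{[r\mu]})(\varphi_0^\mu)\|_{L^P}\lesssim\mu^{-\rho}.
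\end{equation}
This holds uniformly over $\mu\in(0,2]$, $r\ge1$, and $\varphi$ in any bounded set of test functions supported in the unit ball.
\end{assumption}

White noise satisfies \eqref{noise} with $\rho=d_*/2$ and any $\beta$. A Gaussian noise $K*\zeta$, with $K$ compactly supported and $|K*\varphi_0^\mu|(z)\lesssim(|z|+\mu)^{-\rho-d_*/2}$, satisfies it with $\beta=\rho$. For these noises \eqref{exponents} amounts to two familiar conditions. The first, $\alpha>0$, is subcriticality. The second, $\rho-\alpha<d_*/2$, excludes the blow-up of variances. For \eqref{qkpz} it reads $\alpha>1/4$, and it is needed even when $a$ is constant \cite{Hai24}.

A mollifier is a test function $\varrho$ supported in the unit ball with integral one, and we put $\xi_\eps=\varrho_0^\eps*\xi$.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{A1} and \ref{A2} hold and let $\theta\in(0,\alpha\wedge1)$. For every mollifier there are deterministic differential polynomials $C_\eps$, of weight at most $\rho-\alpha$, with the following property. Let $u_\eps(0)$ be smooth, possibly random, and converge in probability to $u_0$ in $C^\theta(\T^d,\cO)$. Let $u_\eps$ be the maximal smooth solution, on $[0,T_\eps)$, of
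\begin{equation}\label{ren}
\partial_tu_\eps=\cD\big(F(u_\eps)+g(u_\eps)\xi_\eps+C_\eps(u_\eps)\big).
\end{equation}
Then there are a random time $T_*>0$ and a random function $u\colon[0,T_*)\times\T^d\to\cO$ such that, for all $T,\iota>0$,
\[
\lim_{\eps\to0}\mathbb P\Big(T<T_*\text{ and }\big(T_\eps\le T\text{ or }\|u_\eps-u\|_{C^\theta([0,T]\times\T^d)}>\iota\big)\Big)=0 .
\]
If $T_*<\infty$, then $\|u(t)\|_{C^\theta}+\operatorname{dist}(u(t,\T^d),\partial\cO)^{-1}\to\infty$ as $t\uparrow T_*$. The pair $(u,T_*)$ depends neither on the mollifier nor on the approximation of $u_0$.
\end{theorem}

A diffeomorphism $\Phi$ defined on $\cO$ acts on $\R^n$-valued differential polynomials, and on the columns of $g$, by $(\Phi_*F)(\Phi(u))=\Phi'(u)F(u)$. This action preserves weights.

\begin{theorem}\label{thm:chain}
Let $\cD$ be the identity and $s=0$. The counterterms $C_\eps=C_\eps[F,g]$ of Theorem \ref{thm:main} can be chosen, simultaneously for all $\cO$, $F$ and $g$, in such a way that
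\[
C_\eps[\Phi_*F,\Phi_*g]=\Phi_*C_\eps[F,g]
\]
for every diffeomorphism $\Phi$. Consequently $\Phi(u)$ is the solution of the transformed equation.
\end{theorem}

Coefficients may also depend on those derivatives of the solution that are continuous. Let $0\le s<q$ and $\cJ u=(\partial^ju)_{|j|\le s}$, and let $\cJ_0$ be the part of $\cJ$ of order $s$.

\begin{corollary}\label{cor}
Let $\cO$ be an open set of $s$-jets, let $g$ be smooth on $\cO$, and let $F$ be a differential polynomial on $\cO$ of weight at most $\bar q=q-s$. Suppose that Assumption \ref{A1} holds with $B_c\cJ_0$ in place of $\cD_0B_c$, and that Assumption \ref{A2} holds. Then there are deterministic differential polynomials $C_\eps$, of weight at most $\rho-\alpha$, such that the conclusions of Theorem \ref{thm:main} hold for $\cJ u_\eps$, where
\begin{equation}\label{jet}
\partial_tu_\eps=F(\cJ u_\eps)+g(\cJ u_\eps)\xi_\eps+C_\eps(\cJ u_\eps).
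\end{equation}
\end{corollary}

Here are some equations that are covered.
\begin{itemize}
\item All parabolic systems $\partial_tu=A^{ij}(u)\partial_i\partial_ju+\Gamma^{ij}(u)(\partial_iu,\partial_ju)+g(u)\xi$, among them cross-diffusion systems and the Ricci--DeTurck flow. One may take space-time white noise if $d=1$, spatial white noise if $d\le3$, and the above Gaussian space-time noises with any $\rho<2$ if $d\ge2$.
\item Conservative fourth-order systems in one dimension with thermal noise ($s=1$, $\bar q=3$, $\rho=5/2$), such as Cahn--Hilliard or thin-film systems, as long as the mobility does not degenerate.
\item By Corollary \ref{cor}, the mean curvature flow of graphs driven by the above Gaussian space-time noises with any $\rho<1$, and the elastic flow of planar graphs driven by space-time white noise.
\end{itemize}
Our statements are local in time and assume smooth coefficients. We do not treat distribution-valued solutions, terms of weight larger than $\bar q$, or the It\^o isometry.

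Two difficulties separate \eqref{main} from a semilinear equation.
\begin{enumerate}
\item To expand the solution one must freeze the principal part at some $c\in\cO$, as in \cite{OW,GH}. The expansions at different points $c$ use different propagators, and yet they have to produce a single local counterterm.
\item The error made by freezing has the same order as the equation, so that integration gains no regularity on it.
\end{enumerate}
We deal with both through one object. Write \eqref{ren} as $R(u)=0$, and consider the \emph{nonlinear resolvent}, which sends $\phi$ to the solution $U$ of $U-\tau R(U)=\phi$.
\begin{enumerate}
\item The resolvent is defined without reference to $c$. On the other hand, its Taylor expansion at $c$ is governed by a Polchinski equation with the massive propagator $(\tau^{-1}+L_c)^{-1}$. Comparing the two descriptions gives the identity \eqref{ward}, from which locality follows in a few lines.
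\item The resolvent acts on continuous functions, and solutions are its fixed points. The classical resolvent identity \cite{CL} becomes a contraction between scales for the defect in the truncated fixed point equation. This takes the place of reconstruction and of the multilevel Schauder estimate.
\end{enumerate}
The flow equation is due to Polchinski \cite{Pol}. Its use for singular SPDEs, with relevant expectations integrated down from the unit scale, is due to Duch \cite{Duch}; see \cite{CF} for non-polynomial semilinear equations. Describing a solution through a truncated expansion goes back to Davie \cite{Dav}, and \eqref{noise} is a variant of the dependence measures of \cite{Wu}.

The paper is organised as follows. Section \ref{sec2} defines the expansion, proves its algebraic identities and fixes the counterterms. Section \ref{sec3} proves that the expansion converges as $\eps\to0$ and constructs the counterterms of Theorem \ref{thm:chain}. Section \ref{sec4} contains the pathwise estimates and the proofs of Theorem \ref{thm:main} and Corollary \ref{cor}. No theorem on singular SPDEs is used as an input.

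\section{Expansion of the resolvent}\label{sec2}

\subsection{Main equation}

Throughout, $\mu,\nu\in(0,1]$ are length scales, and $\tau=\mu^q$, $\sigma=\nu^q$. We mostly omit $\eps$ from the notation. The mollifier is allowed to vary with $\eps$ within a finite set, which will give the independence of the limit.

Let $k\ge2$ and $l\ge0$ be integers, and let $p$ be a tuple whose entries may now vanish. We call $(k,l,p)$ \emph{relevant} if $k\alpha+l+|p|\le\bar q$. A small increase of $\rho$ preserves Assumption \ref{A2}, the inequality $\theta<\alpha$ and the set of relevant triples. We may therefore assume that $k\alpha+l+|p|<\bar q$ for all of them. After decreasing $\beta$ we also have
\begin{equation}\label{beta}
(\bar q-2\alpha)\vee0<\beta<\rho\wedge\tfrac{d_*}2 .
\end{equation}
We look for the counterterm in the form
\[
C_\eps=\sum_{k,l}C^{k,l},\qquad C^{k,l}(u)=\sum_pC^{k,l}_p(u)\,\partial^pu ,
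\]
where $(k,l,p)$ runs over the finitely many relevant triples in which $p$ has no zero entry. The coefficients are taken symmetric under permutations of the entries of $p$ and of the corresponding tensor factors.

Let $F_{\rm top}$ be the part of $F$ of weight $\bar q$. We introduce formal parameters $\fa$ and $\fb$, which count noises and lower order terms:
\begin{gather*}
\mathsf H(u)=F_{\rm top}(u)+\fb\,(F-F_{\rm top})(u)+\fa\,g(u)\xi_\eps+\sum_{k,l}\fa^k\fb^lC^{k,l}(u),\\
\bD=\cD_0+\fb(\cD-\cD_0),\qquad R(u)=-\partial_tu+\bD\mathsf H(u).
\end{gather*}
Equation \eqref{ren} is $R(u)=0$ at $\fa=\fb=1$.

Let $\cE$ be the space of smooth functions on $\R^{1+d}$ each of whose derivatives grows at most polynomially. Almost surely $\xi_\eps\in\cE$. A \emph{series} is a formal sum
\[
K(\psi)=\sum_{\bn=(k,l,m)\ne0}\fa^k\fb^lK^{\bn}(\psi,\dots,\psi),
\]
where $K^\bn$ is a symmetric $m$-linear map on $\cE$. We write $K'(\psi)[\phi]$ for its derivative. We set $|\bn|=k+l+m$ and $\be=(0,0,1)$, and we order indices lexicographically, which is a well-ordering. Series can be substituted into one another.

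Expressions such as $\mathsf H(c+v)$ denote Taylor series in $v$. With
\[
H_0(c;v)=\mathsf H(c+v)-B_cv,\qquad \bL_c=\partial_t-\bD B_c,
\]
we have $R(c+v)=-\bL_cv+\bD H_0(c;v)$. The series $H_0$ has no component $\be$.

By Assumption \ref{A1}, the fundamental solution of $L_c$ is $\mathcal P_c(t,x)=t^{-d/q}\mathcal P_c(1,t^{-1/q}x)$, where $\mathcal P_c(1,\cdot)$ is a Schwartz function that depends smoothly on $c$. The operator $G_\tau=G_\tau(c)=(1+\tau L_c)^{-1}$ on $\cE$ is the convolution with
\begin{equation}\label{kernel}
\mathbf 1_{t>0}\,\tau^{-1}e^{-t/\tau}\mathcal P_c(t,x).
\end{equation}
We also set $\bG_\tau=(1+\tau\bL_c)^{-1}=\sum_l\fb^lG_\tau\big(\tau(\cD-\cD_0)B_cG_\tau\big)^l$. Both operators fix constants.

\subsection{The resolvent and its identities}

We define the series $Y_\tau$ and $H_\tau$ by
\begin{align}
Y_\tau(c;\psi)&=\tau R\big(c+\psi+Y_\tau(c;\psi)\big),\label{defY}\\
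H_\tau(c;w)&=H_0\big(c;w+\tau\bG_\tau\bD H_\tau(c;w)\big).\label{defH}
\end{align}
Thus $c+\psi+Y_\tau$ is the resolvent evaluated at $c+\psi$. Both definitions reduce to an equation $V=W+\tau\bG_\tau\bD H_0(c;V)$ with $W$ given. Since $H_0^\be=0$, such an equation has a unique solution, found by induction on $|\bn|$, and so does its linearisation. Each component is a finite sum of compositions of $G_\tau$, derivatives, products and multiplications by $\xi_\eps$. In particular it is \emph{causal}: its value at time $t$ depends only on its arguments up to time $t$.

\begin{proposition}
For $h\in\R^n$ and $\Lambda=\tau/\sigma$ one has
\begin{gather}
Y_\tau(c;\psi)=\bG_\tau\psi-\psi+\tau\bG_\tau\bD H_\tau(c;\bG_\tau\psi),\label{YH}\\
\partial_\tau H_\tau(c;w)=H_\tau'(c;w)\big[\bG_\tau^2\bD H_\tau(c;w)\big],\label{flow}\\
Y_\tau\big(c;\psi-(\Lambda-1)Y_\sigma(c;\psi)\big)=\Lambda Y_\sigma(c;\psi),\label{resolvent}\\
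h\cdot\partial_cY_\tau(c;\psi)=Y_\tau'(c;\psi)[h],\label{shift}\\
H_\tau'(c;\bG_\tau\psi)[h]=h\cdot\partial_c\big(H_\tau(c;\bG_\tau\psi)\big)+(h\cdot\partial_cB_c)\big(\psi+Y_\tau(c;\psi)\big).\label{ward}
\end{gather}
\end{proposition}

\begin{proof}
For $V=\psi+Y_\tau$, equation \eqref{defY} reads $V=\bG_\tau\psi+\tau\bG_\tau\bD H_0(c;V)$. Hence $H_0(c;V)=H_\tau(c;\bG_\tau\psi)$, which gives \eqref{YH}.

Differentiate \eqref{defH} in $\tau$ and use $\partial_\tau(\tau\bG_\tau)=\bG_\tau^2$. This shows that $\partial_\tau H_\tau$ solves $W=H_0'[\phi+\tau\bG_\tau\bD W]$ with $\phi=\bG_\tau^2\bD H_\tau$. So does $H_\tau'[\phi]$, which proves \eqref{flow}.

Put $\tilde\psi=\psi-(\Lambda-1)Y_\sigma$ and $\tilde Y=\Lambda Y_\sigma$. Then $\tilde\psi+\tilde Y=\psi+Y_\sigma$, so $\tilde Y=\tau R(c+\tilde\psi+\tilde Y)$. Uniqueness gives \eqref{resolvent}.

Let $\Delta_h$ be $h\cdot\partial_c$ minus the derivative in $\psi$ in the direction $h$. This derivation annihilates $c+\psi$. Therefore $W=\Delta_hY_\tau$ solves $W=\tau R'(c+V)[W]$, that is, $W=\tau\bG_\tau\bD H_0'(c;V)[W]$. Thus $W=0$, which is \eqref{shift}. It follows that $\Delta_h$ annihilates $c+V$ and $\mathsf H(c+V)$. Applying it to $H_\tau(c;\bG_\tau\psi)=\mathsf H(c+V)-B_c(c+V)$ gives \eqref{ward}.
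\end{proof}

\subsection{Choice of the counterterms}\label{sec:choice}

Let $K$ be a random $m$-linear map whose law is invariant under conjugation by translations. Then $\E K$ commutes with translations, so it maps the monomials $x^{p_1}/p_1!,\dots,x^{p_m}/p_m!$, multiplied by vectors of $\R^n$, to a polynomial in $x$ of degree at most $|p|$. The value of this polynomial at the origin defines a linear map $\ell_p(K)$ on $(\R^n)^{\otimes m}$. We set
\[
\Loc K=\sum_{|p|<\bar q}\ell_p(K)\,\partial^p .
\]
If $K=\sum_pK_p\partial^p$ with constant deterministic coefficients, then $\ell_p(K)=K_p$. We impose the normalisation
\begin{equation}\label{norm}
\ell_p\big(H_1^{(k,l,m)}(c)\big)=0\qquad\text{for all }c\in\cO,
\end{equation}
whenever $(k,l,p)$ is relevant and $p$ has $m$ entries, none of them zero.

These conditions determine the counterterms. Indeed, if $p$ has $m$ entries, then $C_p^{k,l}$ does not occur in $H_\tau^\bn$ for $\bn<(k,l,m)$. The left-hand side of \eqref{norm} is $C_p^{k,l}(c)$ plus a smooth function of $c$ that involves only coefficients with a smaller index $(k,l,m)$.

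Notice that no condition is imposed when $p$ has a zero entry. The corresponding coefficients of $H_0$ are derivatives of the $C^{k,l}_p$ and cannot be chosen freely. The locality problem is to show that they nevertheless cancel the remaining divergences.

\begin{example}
For \eqref{qkpz}, let $X=G_1(c)\xi_\eps$. With all coefficients evaluated at $c$,
\[
H_1^{(2,0,0)}=g^2\big(a'X\partial_x^2X+f(\partial_xX)^2\big)+gg'X\xi_\eps+C^{2,0}_\emptyset .
\]
Hence $C_\emptyset^{2,0}=-gg'\,\E[X\xi_\eps]-(f-a')g^2\,\E[(\partial_xX)^2]$. The combination $f-a'$ is the one found in \cite{BGN}.
\end{example}

\section{Renormalisation}\label{sec3}

\subsection{Random operators}

We use local H\"older norms $\|f\|_{a;z}$, where $a=0$ or $a\in(-q,q)\setminus\mathbb Z$.
\begin{itemize}
\item For $a<0$ it is the supremum of $r^{-a}|f(\varphi_y^r)|$ over $|y-z|\le1$, $r\le1$, and $\varphi$ supported in the unit ball with $\|\varphi\|_{C^{2q}}\le1$. Using $C^q$ instead gives equivalent norms, up to enlarging the ball.
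\item For $a=0$ it is the supremum of $|f(y)|$ over $|y-z|\le1$.
\item For $a>0$ it is the supremum of $\sum_{|j|<a}|\partial^jf(y)|+|h|^{-a}|(f-T_yf)(y+h)|$ over $|y-z|\le1$ and $|h|\le1$. Here $T_yf$ is the spatial Taylor polynomial of degree less than $a$.
\end{itemize}
Put $\|f\|_{a;z,N}=\sup_y\langle y-z\rangle^{-N}\|f\|_{a;y}$. When a multilinear map $K$ on $\cE$ is regarded as having \emph{type} $a\to a'$, we set
\[
|K|_{z,N}=\sup\big\{\|K(w_1,\dots,w_m)\|_{a';z}:\ \|w_i\|_{a;z,N}\le1\big\}.
\]
Different arguments may carry different exponents $a$.

These norms are finite, for every $N$, for the following classical operations (see e.g.\ \cite[Ch.~13--14]{FH}):
\begin{itemize}
\item inclusions, and derivatives $\partial^j$, of type $a\to a-|j|$;
\item the product, of type $(a,a')\to a\wedge a'$, if $a+a'>0$ or $a=a'=0$;
\item $G_1(c)$ and its derivatives in $c$, of type $a\to a+q$ for $a<0$.
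\end{itemize}
The last item is Schauder's estimate for the rapidly decreasing kernel \eqref{kernel}. We also use Kolmogorov's criterion: if $\|f(\varphi_y^r)\|_{L^P}\lesssim Ar^a$ for all $P$, with $a\le0$, locally uniformly in $y$, then the local norms of $f$ of any exponent less than $a$ are $O(A)$ in every $L^P$.

\begin{definition}
Let $K_\mu=K_{\mu,\eps}(c)$ be random multilinear maps of a given type, such that translating $\zeta$ by $\mu z$ conjugates $K_\mu$ by the translation by $z$. The family has \emph{order} $\gamma$ if
\begin{equation}\label{order}
\big\||K_\mu|_{0,N}\big\|_{L^P}+\sup_{r\ge1}r^\beta\big\||K_\mu-K_\mu^{[r\mu]}|_{0,N}\big\|_{L^P}\lesssim\mu^\gamma
\end{equation}
uniformly in $\mu,\eps\in(0,1]$, and if $\||K_{\mu,\eps}-K_{\mu,\eps'}|_{0,N}\|_{L^P}\to0$ as $\eps,\eps'\to0$ for each $\mu$. Both properties are required for all $N$ and $P$, and for all derivatives in $c$, locally uniformly in $c$.
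\end{definition}

Resampling outside a set changes a random variable, in $L^P$, by at most twice as much as resampling outside a subset. To see this, compare both versions with a third one, resampled independently outside the subset. Hence \eqref{order} implies
\begin{equation}\label{off}
\big\||K_\mu-K_\mu^{[r\mu]}|_{y,N}\big\|_{L^P}\lesssim\mu^\gamma r^{-\beta}\qquad\text{for }|y|\le r/2 .
\end{equation}

Let $S_\mu f=f(\mu\,\cdot)$ and $(\cS_\mu K)(w)=S_\mu K(S_{1/\mu}w)$. Then $\ell_p(\cS_\mu K)=\mu^{-|p|}\ell_p(K)$, and $\Loc$ commutes with $\cS_\mu$. We fix $0<\kappa<\frac13\wedge\frac\alpha2$ and put $b=\bar q-2\kappa$, so that $\beta<\rho<b$.

\begin{lemma}\label{lem:basic}
\textup{(i)} Orders add when families of matching types are substituted into one another.

\textup{(ii)} The family $\mu^{\bar q}S_\mu\xi_\eps$, which has no arguments, has order $\alpha$ for the output exponent $-b$.
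\end{lemma}

\begin{proof}
(i) If an $m$-linear map $\tilde K$ is substituted into one argument of $K$, then
\[
|K\circ\tilde K|_{0,N}\lesssim|K|_{0,N'}\sum_y\langle y\rangle^{mN-N'}|\tilde K|_{y,N},
\]
where $y$ runs over a sufficiently fine lattice and $N'\geq N$. Take $N'$ large and use H\"older's inequality and stationarity. Differences are treated by telescoping and derivatives in $c$ by Leibniz's rule. For the resampling term, note that the left-hand side of \eqref{off} is $O(\mu^\gamma\langle y\rangle^\beta r^{-\beta})$ for all $y$.

(ii) We have $\xi_\eps(\varphi_0^\mu)=\xi(\tilde\varphi_0^{\mu+\eps})$, with $\tilde\varphi$ in a bounded set. Resampling outside radius $r\mu$ changes this by $O((\mu+\eps)^{\beta-\rho}(r\mu)^{-\beta})$. Since $\beta<\rho$, the bound \eqref{noise} holds for $\xi_\eps$, uniformly in $\eps$. Moreover $\|(\xi_\eps-\xi)(\varphi_0^\mu)\|_{L^P}\lesssim(1\wedge\eps/\mu)\mu^{-\rho}$. Kolmogorov's criterion concludes, because $\rho<b$.
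\end{proof}

\subsection{Main estimate}

Put $\hat H_\mu=\mu^{\bar q}\cS_\mu H_\tau$ and $\hat Y_\mu=\cS_\mu Y_\tau$.

\begin{theorem}\label{thm:model}
Under the normalisation \eqref{norm}, and for every $\bn=(k,l,m)$, the families $\hat H^\bn$, of type $q-\kappa\to-b$, and $\hat Y^\bn$, of type $0\to0$, have order $k\alpha+l$.
\end{theorem}

The analytic input is the following statement, which is proved in Section \ref{sec:scale}.

\begin{proposition}\label{prop:scale}
Let $K$ have type $q-\kappa\to-b$ and order $\gamma$, and let $\beta'<\beta$. For $\nu\le\mu$, the map $(1-\Loc)\cS_{\mu/\nu}K_\nu$ satisfies \eqref{order} at the scale $\mu$, with right-hand side $\nu^\gamma(\nu/\mu)^{\beta'}$. For fixed $\mu$ and $\nu$ it is Cauchy as $\eps\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Put $\hat\bG=\cS_\mu\bG_\tau$ and $\hat\bD=\mu^s\cS_\mu\bD$. Their coefficients of $\fb^l$ are deterministic families of order $l$, with the mapping properties of $G_1$ and $\cD_0$. In particular, $\hat\bG$ has type $0\to q-\kappa$, while $\hat\bG\hat\bD$ has the types $s-\kappa\to q-\kappa$ and $-b\to2\kappa$. By \eqref{YH},
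\[
\hat Y(\psi)=\hat\bG\psi-\psi+\hat\bG\hat\bD\hat H(\hat\bG\psi).
\]
So the claim for $\hat Y^\bn$ follows from the claim for $\hat H^{\bn'}$, $\bn'\le\bn$. We prove the latter by induction on $\bn$.

\emph{Step 1: at most one noise.} By \eqref{defH}, $\hat H=(\mu^{\bar q}\cS_\mu H_0)(V)$ with $V=w+\hat\bG\hat\bD\hat H$. After rescaling, each term of $F-F_{\rm top}$ carries at least one factor $\mu$.

For $k=0$ we claim the better output exponent $s-\kappa$. The components of $V$ that occur then have exponent $q-\kappa$. In a product of their derivatives of weight at most $\bar q$, every factor has exponent at least $s-\kappa$. If one factor has a negative exponent, all others are undifferentiated. The product is therefore defined, with exponent $s-\kappa$.

For $k=1$ there are two kinds of terms. In the first, $\mu^{\bar q}S_\mu\xi_\eps$ multiplies factors of exponent $q-\kappa>b$. In the second, exactly one factor is a derivative $\partial^{p_1}$ of a component of $V$ with $k=1$, and has exponent $2\kappa-|p_1|$. The product of the other factors has exponent at least $s+|p_1|-\kappa$. The sum of these two exponents is positive, and both are at least $-b$. Lemma \ref{lem:basic} concludes this case.

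\emph{Step 2: the non-local part.} Let $k\ge2$ and $\gamma=k\alpha+l$. Define
\[
\hat Q_\mu=\mu^{\bar q}\cS_\mu(\tau\partial_\tau H_\tau)=\hat H_\mu'\big[\hat\bG^2\hat\bD\hat H_\mu\big],
\]
where we used \eqref{flow}. The component $\hat Q^\bn$ involves pairs $\hat H^{\bn_1},\hat H^{\bn_2}$ with $\bn_1+\bn_2+(0,l',0)=\bn+\be$. Both $\bn_i$ are larger than $\be$, hence both are smaller than $\bn$. As $\hat\bG^2\hat\bD$ has type $-b\to q-\kappa$, Lemma \ref{lem:basic} shows that $\hat Q^\bn$ has order $\gamma$.

For fixed $\eps$ we may integrate the flow from $\tau=0$ on arguments in $\cE$. Since $H_0^\bn=\Loc H_0^\bn$ for $k\ge2$, this gives
\[
(1-\Loc)\hat H^\bn_\mu=q\int_0^\mu(\mu/\nu)^{\bar q}\,(1-\Loc)\cS_{\mu/\nu}\hat Q^\bn_\nu\,\frac{d\nu}\nu .
\]
By \eqref{beta} we can choose $\beta'<\beta$ with $\gamma+\beta'>\bar q$. Proposition \ref{prop:scale} then bounds the integral by a multiple of $\mu^\gamma$. The Cauchy property follows by dominated convergence.

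\emph{Step 3: the local part.} It remains to show, for $|p|<\bar q$, that $\ell_p(H_\tau^\bn)$ is $O(\mu^{\gamma+|p|-\bar q})$ and Cauchy in $\eps$, together with its derivatives in $c$. These properties hold for
\[
\tau\partial_\tau\ell_p(H^\bn_\tau)=\mu^{|p|-\bar q}\ell_p(\hat Q^\bn_\mu).
\]
If $(k,l,p)$ is not relevant, the exponent $\gamma+|p|-\bar q$ is positive and $\ell_p(H_0^\bn)=0$, so we integrate from $\tau=0$. If it is relevant, the exponent is negative and we integrate from $\tau=1$. We then need to know that
\begin{equation}\label{need}
\ell_p(H_1^\bn)\text{ is bounded, and Cauchy as $\eps\to0$, in }C^\infty(\cO).
\end{equation}
If $p$ has no zero entry, this is \eqref{norm}.

If $p$ has a zero entry, take $\tau=1$ in \eqref{ward} and substitute $\psi=(1+\bL_c)w$ after differentiating. The component $(k,l,m-1)$ of the left-hand side is $mH_1^\bn(c;h,w,\dots,w)$. That of the right-hand side involves only components of $H_1$, $\partial_cH_1$ and $Y_1$ with indices $(k,l',m-1)$, $l'\le l$, which are covered by the induction hypothesis. Polarise, insert monomials for $w$ and take expectations. The result is a polynomial of bounded degree that is bounded and Cauchy as a distribution, hence also at the origin. This proves \eqref{need}.
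\end{proof}

\subsection{Change of scale}\label{sec:scale}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
Write $\lambda=\nu/\mu$ and $K=\nu^{-\gamma}K_\nu$. Derivatives in $c$ commute with all the operations below, so we ignore them. Fix an even test function $\eta$, supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,q$. For every $f$,
\begin{equation}\label{zoom}
\|S_{1/\lambda}f\|_{-b;0}+\lambda^{-b}\|S_{1/\lambda}(f-\eta*f)\|_{-b;0}\lesssim\sup_{|y|\lesssim1/\lambda}\|f\|_{-b;y}.
\end{equation}
Indeed, testing at scale $r$ on the left means testing $f$ at scale $r'=r/\lambda$. If $r'\le1$, this gives $\lambda^br^{-b}$. If $r'>1$, use a partition of unity at the unit scale, and note that $\varphi_y^{r'}-\eta*\varphi_y^{r'}$ has $C^q$ norm $O((r')^{-q}(r')^{-q-d})$.

By stationarity and a union bound with $P$ large, the random variable $\bar K=\sup_{|y|\lesssim1/\lambda}|K|_{y,N+q}$ is $O(\lambda^{-\iota})$ in every $L^P$, for every $\iota>0$.

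\emph{Step 1: expansion.} Let $\|w_i\|_{q-\kappa;0,N}\le1$ and $f=K(S_\lambda w_1,\dots,S_\lambda w_m)$. For $|y|\lesssim1/\lambda$ we have $\|S_\lambda w_i\|_{q-\kappa;y,N}\lesssim1$, and Taylor's formula gives
\[
S_\lambda w_i=\sum_{|j|<q}\lambda^{|j|}\partial^jw_i(\lambda y)\frac{(\cdot-y)^j}{j!}+\lambda^{q-\kappa}\tilde w_{i,y},\qquad\|\tilde w_{i,y}\|_{q-\kappa;y,N+q}\lesssim1,
\]
where $j$ is a spatial multi-index. Define the stationary fields
\[
X_p(y)=\Big(\eta*K\Big(\tfrac{(\cdot-y)^{p_1}}{p_1!},\dots,\tfrac{(\cdot-y)^{p_m}}{p_m!}\Big)\Big)(y),\qquad|p|<\bar q .
\]
They satisfy $\E X_p=\ell_p(K)$. By multilinearity,
\[
(\eta*f)(y)=\sum_{|p|<\bar q}\lambda^{|p|}X_p(y)\,\partial^pw(\lambda y)+O(\lambda^b\bar K).
\]
With $\tilde X_p=X_p-\E X_p$, this and \eqref{zoom} give
\begin{equation}\label{multipole}
\Big\|(1-\Loc)\cS_{1/\lambda}K(w)-\sum_{|p|<\bar q}\lambda^{|p|}(S_{1/\lambda}\tilde X_p)\,\partial^pw\Big\|_{-b;0}\lesssim\lambda^b\bar K .
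\end{equation}

\emph{Step 2: averaging.} We claim that
\begin{equation}\label{average}
\|\tilde X_p(\varphi_y^r)\|_{L^P}\lesssim(1\vee r)^{-\beta},\qquad 0<r\le1/\nu .
\end{equation}
We may assume $r\ge1$. Let $\tilde X_{p,i}(y)$ be the conditional expectation of $\tilde X_p(y)$ given $\zeta$ on the ball of radius $2^i\nu$ about $\nu y$, and let $\tilde X_{p,-1}=0$. By \eqref{order} and Jensen's inequality, the centred fields $\tilde X_{p,i}-\tilde X_{p,i-1}$ are $O(2^{-i\beta})$ in $L^P$ and sum to $\tilde X_p$. The terms with $2^i>r$ therefore contribute $O(r^{-\beta})$.

For $2^i\le r$, cut the support of $\varphi_y^r$ into $O((r/2^i)^{d_*})$ cells of diameter about $2^i$ in the variables on which $\zeta$ depends. Since $r$ does not exceed the period $1/\nu$, the cells fall into a bounded number of classes within which their contributions are independent. The Marcinkiewicz--Zygmund inequality bounds this term by $2^{-i\beta}(2^i/r)^{d_*/2}$. Summing over $i$ and using $\beta<d_*/2$ proves \eqref{average}.

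\emph{Step 3: conclusion.} Let $\beta_p=(\beta-|p|)\vee0$. By \eqref{average} and Kolmogorov's criterion, the local norms of $S_{1/\lambda}\tilde X_p$ with exponent slightly below $-\beta_p$ are $O(\lambda^{\beta_p})$ in $L^P$. We have $\beta_p<q-\kappa-|p|$ and $\beta_p<b$. So the product estimate bounds the sum in \eqref{multipole}, uniformly in $w$, by a random variable that is $O(\lambda^\beta)$ in $L^P$. As $b>\beta$, the first term in \eqref{order} is $O(\lambda^\beta)$.

This also bounds the resampling term for bounded $r$. For large $r$, note that $\Loc\cS_{1/\lambda}K$ is deterministic and that $r\mu=(r/\lambda)\nu$. Then \eqref{zoom}, \eqref{off} and a union bound give $O(\lambda^{-\iota}(r/\lambda)^{-\beta})$, as required. The Cauchy property for fixed $\lambda$ follows from \eqref{zoom} and the formula $\ell_p(K)=\E X_p$.
\end{proof}

\subsection{Chain rule}\label{sec:chain}

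Let $\cD$ be the identity and $s=0$. We replace \eqref{norm} by a covariant normalisation for which Theorem \ref{thm:model} remains true. Since Section \ref{sec4} uses the normalisation only through Theorem \ref{thm:model}, this proves Theorem \ref{thm:chain}.

\begin{proof}[Proof of Theorem \ref{thm:chain}]
\emph{Step 1: the equation determines a connection.} On functions of $x_1$ alone one can write, in a unique way,
\[
F_{\rm top}(u)=A(u)\big(\partial_1^qu+q_*\Gamma(u)(\partial_1^{q-1}u,\partial_1u)+\dots\big).
\]
The dots contain only derivatives of order at most $q-2$. Here $q_*=q$ if $q>2$, while $q_*=1$ and $\Gamma$ is symmetric if $q=2$. The matrix $A$ is invertible by Assumption \ref{A1}. Since
\[
\partial_1^q\Phi(u)=\Phi'\partial_1^qu+q_*\Phi''(\partial_1^{q-1}u,\partial_1u)+\dots,
\]
the coefficient $\tilde\Gamma$ of $\Phi_*F$ satisfies $\Phi'\Gamma=\Phi''+\tilde\Gamma(\Phi',\Phi')$. This is the transformation law of Christoffel symbols. Let $\chi_c=\exp_c^{-1}$ be the normal coordinates of $\Gamma$ at $c$. They depend smoothly on $c$ and satisfy
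\begin{equation}\label{normal}
\chi_c(c)=0,\qquad\chi_c'(c)=\mathrm{id},\qquad\tilde\chi_{\Phi(c)}\circ\Phi=\Phi'(c)\,\chi_c .
\end{equation}

\emph{Step 2: the normalisation.} Let $\check H(c)$ and $\check Y(c)$ be the series \eqref{defH} and \eqref{defY} built from $(\chi_c)_*\mathsf H$, at the base point $0$ and at $\tau=1$. Their frozen operator is again $L_c$. We impose \eqref{norm} with $\check H(c)$ in place of $H_1(c)$.

The Taylor coefficient of degree $m$ of $(\chi_c)_*C^{k,l}$ at $0$ is that of $C^{k,l}$ at $c$, plus terms involving only its Taylor coefficients of lower degree. As in Section \ref{sec:choice}, the new conditions thus have a unique smooth solution. They are preserved by linear changes of variables. By \eqref{normal}, the $\Phi_*C^{k,l}$ therefore satisfy the conditions for $(\Phi_*F,\Phi_*g)$. Uniqueness gives the covariance.

\emph{Step 3: convergence.} In the proof of Theorem \ref{thm:model}, the normalisation served only to establish \eqref{need}. At that point the theorem was known for all indices smaller than $\bn$.

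Put $\check V=\psi+\check Y(\psi)$ and $c+V=\exp_c\check V$. Then \eqref{defY} reads $\check V-\psi=\chi_c'(c+V)R(c+V)$. Equivalently, $V-R(c+V)=\tilde\psi$, where
\[
\tilde\psi=\exp_c\check V-c-\exp_c'(\check V)(\check V-\psi).
\]
It follows that $\check V=\chi_c(c+\tilde\psi+Y_1(c;\tilde\psi))$. Now $\tilde\psi-\psi$ is a pointwise power series in $(\check V,\psi)$ with no terms of degree less than two. By induction, $\check Y^\bn-Y_1^\bn$ is therefore a finite sum of compositions of pointwise products and of maps $Y_1^{\bn'}$ with $\bn'<\bn$. By Lemma \ref{lem:basic}, used at $\mu=1$, it is bounded and Cauchy with type $0\to0$.

Finally, \eqref{YH} gives
\[
(\check H^\bn-H_1^\bn)(w)=(1+L_c)(\check Y^\bn-Y_1^\bn)\big((1+L_c)w\big).
\]
Inserting monomials and taking expectations shows that $\ell_p(\check H^\bn-H_1^\bn)$ is bounded and Cauchy in $C^\infty(\cO)$. Since $\ell_p(\check H^\bn)=0$ for the relevant $p$ with no zero entry, \eqref{need} holds.
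\end{proof}

\section{Local-in-time solutions}\label{sec4}

Fix $\delta\in(0,\theta]$ with $\theta+\delta<\alpha\wedge1$, an integer $n_*\ge3q/\theta$, and $N=n_*+4q$. From now on the scales $\mu$ and $\nu$ are dyadic. We write $t$ and $y_0$ for the time coordinates of $z$ and $y$, and $[v]$ for the $\theta$-H\"older seminorm of $v$. Put
\[
\|\psi\|_{z,\mu}=\sup_y\langle\mu^{-1}(y-z)\rangle^{-N}|\psi(y)| .
\]
By density, the maps $Y_\tau^\bn$ and their identities extend to continuous functions of polynomial growth.

Let $\cK\subset\cO$ be compact, and let $\cK^+\subset\cO$ be a compact neighbourhood of it. We denote by $\mn Y$ the smallest constant such that
\begin{equation}\label{modelnorm}
|(\partial_c^iY_\tau^\bn)(c;\psi_1,\dots,\psi_m)(z)|\le\mn Y\,(1+|t|)\,\mu^{(k+l)(\theta+\delta)}\prod_j\|\psi_j\|_{z,\mu}
\end{equation}
for all $|\bn|\le n_*$, $|i|\le2$, $c\in\cK^+$, $\mu$ and $z$.

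\emph{The family $Y_\eps$ is bounded and Cauchy in $L^P$ for this seminorm.} Indeed, the components with $k=l=0$ are deterministic, scale invariant and independent of $\eps$. For the others we have $k\alpha+l>(k+l)(\theta+\delta)$, and we use Theorem \ref{thm:model}. The supremum over $c$ is controlled by Sobolev embedding. By spatial periodicity and a union bound, the supremum over $z$ costs a factor $\mu^{-(q+d)/P}$. For $P$ large the sum over dyadic $\mu$ converges, and dominated convergence applies.

The rest of the argument is deterministic. Its core is the next statement, whose proof occupies Sections \ref{sec:defect} and \ref{sec:stab}.

\begin{proposition}\label{prop:stab}
For every $\cK$ there is $C_0\ge1$ such that, for every $M\ge1$, there are $T_0\in(0,1]$ and $C$ with the following property. Let $T\le T_0$, and let $u,\tilde u$ be smooth $\cK$-valued solutions of \eqref{ren} on $[0,T]$, for two possibly different values of $\eps$, with expansions $Y,\tilde Y$. If $[u],[\tilde u],\mn Y,\mn{\tilde Y}\le M$, then
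\[
[u]\le C_0[u(0)]+1,\qquad\|u-\tilde u\|_{C^\theta}\le C\big(\|u(0)-\tilde u(0)\|_{C^\theta}+\mn{Y-\tilde Y}\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For fixed $\eps$, \eqref{ren} is a quasilinear parabolic system with smooth coefficients, so it has a unique maximal smooth solution \cite{Eid}. This solution continues as long as it stays in a compact subset of $\cO$ with bounded $C^\theta$ norm. To see this, let $X=1+\|u_\eps\|_{C^{q+\theta}}$. Apart from the principal part, each term of \eqref{ren} either has weight less than $q$, or has weight $q$ and at least two differentiated factors. By interpolation, its $C^\theta$ norm is $O(X^{1-\theta/q})$. The Schauder estimate for linear parabolic systems with $C^\theta$ coefficients \cite{Sol} gives $X\lesssim X^{1-\theta/q}$, and higher norms follow by iteration.

Take any sequence $\eps\to0$. Pass to a subsequence along which, almost surely, the initial data converge and $Y_\eps$ is Cauchy for a sequence of compact sets exhausting $\cO$. Fix such a realisation.

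Let $\cK$ be a compact neighbourhood of the range of $u_0$, and choose $M\ge C_0\sup_\eps[u_\eps(0)]+2$ with $M\ge\sup_\eps\mn{Y_\eps}$. The seminorm of $u_\eps$ on $[0,T]$ is continuous in $T$. As long as it is at most $M$, we have $|u_\eps(t)-u_\eps(0)|\le Mt^{\theta/q}$. By the first bound of Proposition \ref{prop:stab} and a continuity argument, for small $\eps$ the $u_\eps$ exist on a common time interval, stay in $\cK$ and satisfy $[u_\eps]\le M$. By the second bound they converge there.

Let $T_*>0$ be the supremum of the times up to which $u_\eps$ converges in $C^\theta$ to an $\cO$-valued limit $u$. Suppose that $T_*<\infty$ and that the blow-up criterion fails along times $t_i\uparrow T_*$. Moving the time origin to $t_i$ multiplies $\mn{\,\cdot\,}$ by at most $1+T_*$. So the preceding argument restarts at each $t_i$, on an interval whose length does not depend on $i$. This contradicts the definition of $T_*$.

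Two subsequences as above can be merged into a third one, even if they use different mollifiers or approximations of $u_0$, because $Y_\eps$ is Cauchy in probability. The two limits then agree up to the time $T_*$ of the merged sequence, and the blow-up criterion forces the three times to coincide. Thus $(u,T_*)$ is the same for all of them, and convergence in probability follows.
\end{proof}

\subsection{The defect of a solution}\label{sec:defect}

We work under the hypotheses of Proposition \ref{prop:stab}. We extend $u$ by $u(0)$ for $t\le0$ and by $u(T)$ for $t\ge T$, and likewise $\tilde u$. Let $\Lambda=\tau/\sigma$ be a large power of $2^q$. Constants $C_0$ may depend on the equation, $\theta$ and $\cK$. Constants $C$ may also depend on $M$ and $\Lambda$. Neither depends on $T$ or on the scales.

The \emph{defect} of $u$ is
\[
e_\tau(z)=\cY_\tau\big(u(z);u-u(z)\big)(z),\qquad\text{where}\quad\cY_\tau=\sum_{|\bn|\le n_*}Y_\tau^\bn .
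\]
It would vanish if we could use the exact resolvent and there were no initial time. We measure it with the weight $\omega_\tau(t)=(1+t_+/\tau)^{-3/2}$, and set
\[
E_\mu=\sup_{0<t\le T,\ x}\frac{|e_\tau(z)|}{\mu^\theta\omega_\tau(t)},\qquad I_\mu=\sup_{t\le0,\ x}\frac{|e_\tau(z)|}{\mu^\theta(1+|t|)} .
\]
The equation enters only through the following qualitative fact.

\begin{lemma}\label{lem:finite}
One has $\sup_\mu E_\mu<\infty$.
\end{lemma}

\begin{proof}
In this proof, constants depend on $u$ and on the smooth noise. Let $\hat u$ be a smooth extension of $u|_{[0,T]}$ with bounded derivatives. We have $|u-\hat u|(y)\lesssim(y_0)_-$ for $y_0\le T$. By causality and \eqref{modelnorm}, replacing $u$ by $\hat u$ changes $e_\tau(z)$ by $O(\tau\omega_\tau(t))$.

On $\cE$ we have $G_\tau=1-\tau G_\tau L_c=1+O(\tau)$. By \eqref{YH}, $Y_\tau=\tau\bG_\tau(-\bL_c\psi+\bD H_\tau(c;\bG_\tau\psi))$. Hence each component of $Y_\tau(c;\hat u-c)$ is $\tau$ times the same component of $R(c+(\hat u-c))$, up to $O(\tau^2)$.

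Take $c=u(z)$ and evaluate at $z$. All terms with an undifferentiated factor $\hat u-c$ vanish. The remaining ones have $|\bn|\le q/\theta+1\le n_*$, and they sum to $R(u)(z)=0$. So $|e_\tau(z)|\lesssim\tau\omega_\tau(t)+\tau^2\lesssim\mu^\theta\omega_\tau(t)$.
\end{proof}

Let $\fd=\|u-\tilde u\|_{C^\theta}+\mn{Y-\tilde Y}$. Let $\|\cdot\|^-_{z,\mu}$ be defined like $\|\cdot\|_{z,\mu}$, with the supremum restricted to $y_0\le t$.

\begin{lemma}\label{lem:step}
With $G_\tau=G_\tau(u(z))$, define $Z_\tau(z)$ and $W_\tau(z)$ by
\begin{align}
e_\tau(z)&=(G_\tau u-u)(z)+Z_\tau(z),\label{first}\\
e_\tau(z)&=e_\sigma(z)+(\Lambda-1)(G_\tau e_\sigma)(z)+W_\tau(z).\label{second}
\end{align}
Then, for all $z$,
\[
|Z_\tau(z)|\le C(1+|t|)\mu^{\theta+\delta},\qquad|(Z_\tau-\tilde Z_\tau)(z)|\le C\fd\,(1+|t|)\mu^{\theta+\delta},
\]
and, for $t\in[0,T]$,
\begin{align*}
|W_\tau(z)|&\le C\mu^\delta\|e_\sigma\|^-_{z,\mu}+C\mu^{n_*\theta},\\
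|(W_\tau-\tilde W_\tau)(z)|&\le C\mu^\delta\big(\|e_\sigma-\tilde e_\sigma\|^-_{z,\mu}+\fd\|\tilde e_\sigma\|^-_{z,\mu}\big)+C\fd\,\mu^{n_*\theta}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{modelnorm}, for $c\in\cK^+$ and $|i|\le2$,
\begin{equation}\label{term}
|(\partial_c^iY^\bn_\tau)(c;u-c)(y)|\le C(1+|y_0|)\,\mu^{(k+l)(\theta+\delta)}\big(\mu^\theta+|u(y)-c|\big)^m .
\end{equation}
Since $Y_\tau^\be=G_\tau-1$, this gives the bound on $Z_\tau$.

Now fix $z$ with $t\in[0,T]$, and put $c=u(z)$ and $\psi=u-c$. By \eqref{term},
\[
\|\psi\|_{z,\mu}+\|e_\sigma\|_{z,\mu}\le C\mu^\theta,\qquad\|Y_\sigma^\bn(c;\psi)\|_{z,\mu}\le C\mu^{|\bn|\theta}.
\]
Replace $Y$ by $\cY$ in \eqref{resolvent}. The two sides then differ by finitely many compositions of total degree larger than $n_*$. Hence
\begin{equation}\label{trunc}
\cY_\tau\big(c;\psi-(\Lambda-1)\cY_\sigma(c;\psi)\big)(z)=\Lambda e_\sigma(z)+O(\mu^{n_*\theta}).
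\end{equation}

Next we claim that
\begin{equation}\label{recentre}
|\cY_\sigma(c;\psi)(y)-e_\sigma(y)|\le C(1+|y_0|)(\mu+|y-z|)^{n_*\theta}.
\end{equation}
If $|y-z|$ is bounded below, this is immediate from \eqref{term}. If $|y-z|$ is small in terms of $M$, the segment from $u(z)$ to $u(y)$ lies in a fixed compact subset of the interior of $\cK^+$. By \eqref{shift}, the derivative of $c'\mapsto\cY_\sigma(c';u-c')(y)$ telescopes to $\sum_{|\bn|=n_*}(\partial_cY_\sigma^\bn)(c';u-c')(y)$. Integrating along the segment and using \eqref{term} proves \eqref{recentre}.

We may therefore replace $\cY_\sigma(c;\psi)$ by $e_\sigma$ in \eqref{trunc}. Expand the left-hand side by multilinearity. The terms without $e_\sigma$ sum to $e_\tau(z)$. The component $\be$ contributes in addition $-(\Lambda-1)(G_\tau e_\sigma-e_\sigma)(z)$. Every other term has an argument $e_\sigma$, and either has a second argument or has $k+l\ge1$. By causality it is $O(\mu^\theta\|e_\sigma\|^-_{z,\mu})$. This proves the bound on $W_\tau$.

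Each error above is a finite sum, or an integral along the segment, of compositions of the $Y^\bn$ and $\partial_cY^\bn$. By \eqref{modelnorm}, these maps are Lipschitz in the base point. To compare the errors for $u$ and $\tilde u$, change one ingredient at a time, starting with the arguments $e_\sigma$. Changing an operator, a base point or an argument $u-c'$ gives the same bound multiplied by $C\fd$. In the terms of size $\mu^{n_*\theta}$ the same is true for the arguments $e_\sigma$, because $\|e_\sigma-\tilde e_\sigma\|_{z,\mu}\le C\fd\mu^\theta$. This yields the two remaining bounds.
\end{proof}

\subsection{A priori bound and stability}\label{sec:stab}

\begin{lemma}\label{lem:holder}
Let $v$ be $\theta$-H\"older on $[0,T]\times\T^d$, and extend it like $u$. Suppose that
\[
|(G_\tau(u(z))v-v)(z)|\le A\mu^\theta\qquad\text{for }t\in[0,T],\ \mu\le\mu_0 .
\]
If $\mu_0$ is small in terms of $M$, and $T$ is small in terms of $\mu_0$, then $[v]\le C_0(A+[v(0)])$.
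\end{lemma}

\begin{proof}
Let $z,z'\in[0,T]\times\R^d$ be at distance $h$, and let $\Theta$ be large. If $2\Theta h\le\mu_0$, choose a dyadic $\mu\in[\Theta h,2\Theta h)$. The operators $G_\tau$ fix constants, and $G_1$ has type $0\to q-\kappa$ with $q-\kappa>1$. Therefore
\begin{align*}
|G_\tau(u(z))v(z)-G_\tau(u(z))v(z')|&\le C_0[v]\mu^{\theta-1}h,\\
|(G_\tau(u(z))-G_\tau(u(z')))v(z')|&\le C_0Mh^\theta[v]\mu^\theta .
\end{align*}
It follows that
\[
h^{-\theta}|v(z)-v(z')|\le4\Theta^\theta A+C_0(\Theta^{\theta-1}+M\mu_0^\theta)[v].
\]
If $2\Theta h>\mu_0$, comparison with time zero bounds the same quotient by $[v(0)]+2(2\Theta/\mu_0)^\theta T^{\theta/q}[v]$. Choose $\Theta$, then $\mu_0$, then $T$, so that the coefficient of $[v]$ is at most $1/2$ in both cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
\emph{Step 1: contraction between scales.} The $L^1$ norm in $x$ of the kernel \eqref{kernel} is at most $C_0\tau^{-1}e^{-t/\tau}$, and the same holds for its derivative in $c$. For $t\in[0,1]$ we have
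\begin{equation}\label{weights}
\int_0^t\frac{e^{-(t-y_0)/\tau}}\tau\,\omega_\sigma(y_0)\,dy_0\lesssim\frac{\omega_\tau(t)}\Lambda,\qquad\int_{-\infty}^0\frac{e^{-(t-y_0)/\tau}}\tau(1+|y_0|)\,dy_0\lesssim\omega_\tau(t),
\end{equation}
with absolute constants. For the first bound use $\int_0^\infty\omega_\sigma=2\sigma$, and split the integral at $t/2$ when $t\ge\tau$. Our choice of $N$ and $n_*$ also gives, for $t\in[0,T]$,
\[
\|e_\sigma\|^-_{z,\mu}\le C(E_\nu+I_\nu)\mu^\theta\omega_\tau(t),\qquad\mu^{n_*\theta}\le C\mu^{\theta+\delta}\omega_\tau(t).
\]
We insert these bounds into \eqref{second}. The factor $\Lambda^{-1}$ in \eqref{weights} compensates the factor $\Lambda-1$, and $\nu^\theta=\Lambda^{-\theta/q}\mu^\theta$. We obtain
\[
E_\mu\le C_0\Lambda^{-\theta/q}E_\nu+C_0\Lambda I_\nu+C\mu^\delta(E_\nu+I_\nu+1).
\]
Fix $\Lambda$ such that $C_0\Lambda^{-\theta/q}\le1/4$. It does not depend on $M$, so we absorb it into $C_0$ from now on.

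By \eqref{first} and causality, $I_\mu\le C_0[u(0)]+C\mu^\delta$. Take $\mu_0$ small and take the supremum over $\mu\le\mu_0$, which is finite by Lemma \ref{lem:finite}. This gives
\begin{equation}\label{Ebound}
\sup_{\mu\le\mu_0}(E_\mu+I_\mu)\le C_0[u(0)]+C\mu_0^\delta .
\end{equation}
By \eqref{first}, Lemma \ref{lem:holder} applies to $v=u$ with $A=C_0[u(0)]+C\mu_0^\delta$. For $\mu_0$ small this is the first claim.

\emph{Step 2: differences.} Define $E'_\mu$ and $I'_\mu$ like $E_\mu$ and $I_\mu$, with $e_\tau-\tilde e_\tau$ in place of $e_\tau$. Put
\[
A=\|u(0)-\tilde u(0)\|_{C^\theta}+\|u-\tilde u\|_\infty+\mu_0^\delta\fd .
\]
We have $|(G_\tau(u(z))-G_\tau(\tilde u(z)))\tilde u(z)|\le C\|u-\tilde u\|_\infty\mu^\theta$. Subtracting the two versions of \eqref{first} thus gives, for $\mu\le\mu_0$,
\begin{equation}\label{diff}
\big|(e_\tau-\tilde e_\tau)(z)-(G_\tau(u(z))-1)(u-\tilde u)(z)\big|\le CA(1+|t|)\mu^\theta .
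\end{equation}
In particular $I'_\mu\le CA$.

Subtracting the two versions of \eqref{second} produces one new term, $(\Lambda-1)(G_\tau(u(z))-G_\tau(\tilde u(z)))\tilde e_\sigma(z)$. By \eqref{weights} and by \eqref{Ebound} for $\tilde u$, it is at most $C\|u-\tilde u\|_\infty\mu^\theta\omega_\tau(t)$. The argument of Step 1 now gives $E'_\mu\le\frac12E'_\nu+CA$ for $\mu\le\mu_0$, and hence $E'_\mu\le CA$.

By \eqref{diff} and Lemma \ref{lem:holder}, $[u-\tilde u]\le CA$, where $C$ does not depend on $\mu_0$ or $T$. Finally,
\[
\|u-\tilde u\|_\infty\le\|u(0)-\tilde u(0)\|_\infty+T^{\theta/q}[u-\tilde u].
\]
Choosing first $\mu_0$ and then $T_0$ small, we absorb the terms containing $[u-\tilde u]$ and obtain the second claim.
\end{proof}

\begin{remark}
The bound \eqref{Ebound} passes to the limit $\eps\to0$. Isolating the components with $|\bn|=1$ gives, for small $t>0$ and with $c=u(z)$,
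\[
\big(u-G_\tau(c)u\big)(z)=\big(\tau G_\tau(c)\cD_0\,g(c)\xi\big)(z)+O(\mu^{2\theta})\qquad\text{as }\mu\to0 .
\]
The solution of the frozen linear equation $L_cv=\cD_0\,g(c)\xi$ satisfies the same identity with no error. In this sense the noise survives in the limit.
\end{remark}

\subsection{Coefficients depending on derivatives}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $A_0=-(-\Delta)^{q/2}$. Choose a homogeneous operator $A_1$ of order $\bar q$, with constant coefficients and acting on the components of order $s$ of a jet, such that $A_1\cJ=A_0$. Then $\mathcal A=A_0-\cJ A_1$ satisfies $\mathcal A\cJ=0$. It factorises as $\mathcal A=\cD'\nabla^{\bar q}$, with $\cD'$ of order at most $s$. Consider the system
\[
\partial_tU=\cJ\big(F(U)+g(U)\xi\big)+\cD'\nabla^{\bar q}U .
\]
It has the form \eqref{main} with $\cD=(\cJ,\cD')$.

Its principal symbol is that of $A_0+\cJ_0(B_c-A_1)$. A product of two matrices has the same non-zero eigenvalues in either order. So each eigenvalue of this symbol is either the symbol of $A_0$ or an eigenvalue of the symbol of $A_0+(B_c-A_1)\cJ_0=B_c\cJ_0$. Hence Assumption \ref{A1} holds, and Theorem \ref{thm:main} applies.

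The second component $\nabla^{\bar q}U$ is linear with constant coefficients, so it cancels in $H_0$. By \eqref{norm}, it receives no counterterm. The renormalised system is therefore
\[
\partial_tU_\eps=\cJ f_\eps+\mathcal AU_\eps,\qquad f_\eps=F(U_\eps)+g(U_\eps)\xi_\eps+C_\eps(U_\eps).
\]
If $u_\eps$ solves \eqref{jet}, then $\cJ u_\eps$ solves this system. Conversely, let $U_\eps$ be its solution with $U_\eps(0)=\cJ u_\eps(0)$, and set $u_\eps(t)=u_\eps(0)+\int_0^tf_\eps$. Then $W=U_\eps-\cJ u_\eps$ solves $\partial_tW=\mathcal AW$ with $W(0)=0$, so all its Fourier coefficients vanish. Thus $U_\eps=\cJ u_\eps$ and $u_\eps$ solves \eqref{jet}, which completes the proof.
\end{proof}

\end{document}
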